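# Weyl's law for the Robin Laplacian on rough domains: a necessary and sufficient condition

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kachmar, Keraval and Raymond proved a Weyl formula for the negative eigenvalues of the strongly attractive Robin Laplacian on $C^3$ domains. It is now known for Lipschitz domains. We determine exactly when it holds in a class containing all bounded $H^1$-extension domains with Ahlfors regular boundary, in every dimension. It holds if and only if the Hausdorff measure of the boundary equals the De Giorgi perimeter, and it then extends uniformly to the whole spectrum. For uniform domains with Ahlfors regular boundary, Weyl's law is equivalent to rectifiability of the boundary. The same criteria apply to the Steklov problem.

## 1. Introduction

Let $\Omega\subset\mathbb R^d$, $d=n+1\ge2$, be bounded, open and connected. Put $\Gamma=\partial\Omega$ and $\sigma=\mathcal H^n|_\Gamma$. The Robin Laplacian $L_\alpha$ is defined by the form
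$$q_\alpha[u]=\int_\Omega|\nabla u|^2dx-\alpha\int_\Gamma u^2d\sigma,\qquad u\in H^1(\Omega).$$
Let $N(\alpha,E)$ be the number of its eigenvalues below $E$. Let $\omega_k$ be the volume of the unit ball of $\mathbb R^k$, and set
$$c_k=(2\pi)^{-k}\omega_k,\qquad w(\lambda)=c_n(1-\lambda)_+^{n/2}.$$
For $0\le\lambda<1$, Weyl's law is the statement
$$N(\alpha,-\lambda\alpha^2)\sim w(\lambda)\,\mathcal H^n(\Gamma)\,\alpha^n\qquad(\alpha\to+\infty).\tag{$W_\lambda$}$$
The operator of Kachmar, Keraval and Raymond [KKR] is $h^2L_\alpha$ with $\alpha=h^{-1/2}$. Their Theorem 1.2 is $(W_0)$ for $C^3$ boundaries.

### Previous results

The number $N(\alpha,0)$ also counts the Steklov eigenvalues below $\alpha$. In that form, $(W_0)$ goes back to Sandgren [S] for $C^2$ boundaries and Agranovich [A] for piecewise $C^1$ boundaries. The strongest results known to me are the following.

* Rozenblum [R] proved $(W_0)$ for Lipschitz domains in all dimensions, allowing weights and variable coefficients. For locally uniform domains with $\sigma(B(x,r))\le Cr^n$, he noted the upper bound $N(\alpha,0)=O(\alpha^n)$.
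* For $d=2$, Karpukhin, Lagacé and Polterovich [KLP] used conformal maps to prove $(W_0)$ for a class of finitely connected domains that includes chord-arc domains and some cusps.
* For $C^{1,1}$ boundaries, the uniform comparison theorem of Girouard, Karpukhin, Levitin and Polterovich [GKLP] yields $(W_\lambda)$ for all $\lambda$. It gives the remainder $O(\alpha^{n-1})$ for $C^{2,\beta}$ boundaries. See also [HK] for smooth planar domains, [K] for curvilinear polygons, and [FG] for eigenvalue sums on $C^1$ domains.

### New results

Write $\Gamma_r=\{x\in\mathbb R^d:\operatorname{dist}(x,\Gamma)<r\}$. Call $\Omega$ **admissible** if:

* **(A1)** there is a bounded linear extension operator $\mathcal E:H^1(\Omega)\to H^1(\mathbb R^d)$;
* **(A2)** for some constants $M,C$, we have $\sigma(B(x,r))\le M\omega_nr^n$ for all $x,r$, and $|\Gamma_r|\le Cr$ for $0<r\le1$.

Section 2 shows that $L_\alpha$ is then well defined and has discrete spectrum.

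Condition (A2) holds if $\Gamma$ is *Ahlfors regular*, that is, $\sigma(B(x,r))\asymp r^n$ for $x\in\Gamma$ and $r\le1$. By Jones [J], (A1) holds if $\Omega$ is *uniform*. This means that any $x,x'\in\Omega$ are joined in $\Omega$ by a curve of length at most $C_0|x-x'|$ whose points $z$ satisfy $\operatorname{dist}(z,\Gamma)\ge C_0^{-1}\min(|z-x|,|z-x'|)$.

Let $F\subset\Gamma$ be De Giorgi's reduced boundary, and put
$$K=\Gamma\setminus F,\qquad P=\sigma(F),\qquad D=\sigma(K).$$
Thus $P$ is the perimeter of $\Omega$ and $\mathcal H^n(\Gamma)=P+D$. A set is *rectifiable* if countably many Lipschitz images of $\mathbb R^n$ cover it up to an $\mathcal H^n$-null set.

**Theorem 1.** *For an admissible domain, the following are equivalent.*

1. *$(W_0)$ holds.*
2. *$(W_\lambda)$ holds for some $\lambda\in[0,1)$.*
3. *As $\alpha\to+\infty$, uniformly in $E\in\mathbb R$,*
$$N(\alpha,E)=c_d|\Omega|E_+^{d/2}+c_n\mathcal H^n(\Gamma)(\alpha^2+E)_+^{n/2}+o\big(\alpha^n+E_+^{d/2}\big).$$
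4. *$\mathcal H^n(\Gamma)=P$.*

*If $\Omega$ is uniform and $\Gamma$ is Ahlfors regular, they are also equivalent to:*

5. *$\Gamma$ is rectifiable.*

In the last setting, for $d\ge3$, condition 5 is equivalent to absolute continuity of $\sigma$ with respect to harmonic measure [ABHM]. So Weyl's law detects that property too.

The second theorem also covers domains where the law fails. For $\lambda\ge0$, let $\Phi_-(\lambda)$ and $\Phi_+(\lambda)$ be the lower and upper limits of $\alpha^{-n}N(\alpha,-\lambda\alpha^2)$ as $\alpha\to\infty$.

**Theorem 2.** *Let $\Omega$ be admissible.*

* (a) *For $\lambda>1/4$, $\ \Phi_\pm(\lambda)=w(\lambda)P$.*
* (b) *If $\Gamma$ is rectifiable, then $\Phi_\pm(\lambda)=w(\lambda)P+c_n(\frac14-\lambda)_+^{n/2}D$ for all $\lambda\ge0$.*
* (c) *For all $\lambda\ge0$, $\ \Phi_-(\lambda)\le w(\lambda)(P+0.98D)$.*
* (d) *If $D>0$, then $\Phi_-(0)>c_nP$.*

To my knowledge, these results are new in three respects.

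* They prove $(W_0)$ well beyond the Lipschitz class in every dimension, for instance on all chord-arc domains.
* They give a necessary and sufficient condition, which is new also in the plane.
* The formula in condition 3 is new even for Lipschitz domains.

Section 6 shows that $(W_0)$ can fail in every dimension, that the threshold $1/4$ is sharp, and that $\alpha^{-n}N(\alpha,0)$ need not converge. We do not treat the weights of [R], the cusps of [KLP], or the curvature asymptotics of [KKR, Theorem 1.1].

### Method

We compare the Neumann-to-Dirichlet operator with the single layer operator, whose spectrum on rough surfaces was studied by Rozenblum and Tashchiyan [RT]. Rozenblum [R] describes this route and its obstacle: the double layer operator need not be compact. We introduce a semiclassical parameter and show by blow-up that the corresponding error affects a negligible number of eigenvalues. The perturbation arguments are in the spirit of Birman and Solomyak [BS]. Necessity rests on the fact that Hausdorff measure has upper density at most $1$ almost everywhere.

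## 2. Preliminaries

From now on $\Omega$ is admissible, functions are real and balls are open. Unsubscripted constants $c,C$ depend only on $\Omega$.

### Geometric facts

For a Borel set $A\subset\Gamma$, define the rescaled measure $\sigma^A_{y,\ell}(B)=\ell^{-n}\sigma(A\cap(y+\ell B))$. It satisfies the same growth bound as $\sigma$. Convergence of measures is tested on $C_c(\mathbb R^d)$. We use the following known facts.

**(G1)** By (A1), $|\Omega\cap B(x,r)|\ge cr^d$ for $x\in\overline\Omega$ and $r\le1$ [HKT, Theorem 2].

**(G2)** For $\sigma$-a.e. $y$, $\ \limsup_{r\to0}\sigma(B(y,r))/(\omega_nr^n)\le1$. For a.e. $y\notin A$, $\ \sigma^A_{y,\ell}\to0$ as $\ell\to0$ [M, Theorem 6.2]. If $A$ is rectifiable, then for a.e. $y\in A$ the measures $\sigma^A_{y,\ell}$ converge to $\mathcal H^n$ on a hyperplane through $0$ [AFP, Theorem 2.83].

**(G3)** Since $\mathcal H^n(\Gamma)<\infty$, the set $\Omega$ has finite perimeter. By De Giorgi's theorem, $F$ is rectifiable. At each $y\in F$, the sets $(\Omega-y)/\ell$ converge locally in measure to a half-space $H_y$, and $\sigma^F_{y,\ell}\to\mathcal H^n|_{\partial H_y}$. By Federer's theorem, $\Omega$ has Lebesgue density $0$ or $1$ at $\mathcal H^n$-a.e. point outside $F$ [AFP, §3.5].

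By (G1), $\Omega$ therefore has density $1$ at $\sigma$-a.e. point of $K$.

Let $\phi\ge0$ be nonincreasing, with $I(\phi)=\int_{\mathbb R^n}\phi(|z|)\,dz<\infty$. The layer-cake formula, (A2), (G2) and Fatou's lemma give
$$\ell^{-n}\!\int\phi\Big(\frac{|x-y|}\ell\Big)d\sigma(x)\le MI(\phi),\qquad \limsup_{\ell\to0}\ \ell^{-n}\!\int\phi\Big(\frac{|x-y|}\ell\Big)d\sigma(x)\le I(\phi).\tag{1}$$
The first bound holds for all $y$, and the second for $\sigma$-a.e. $y$.

### The single layer operator

For $\varepsilon\ge0$, let
$$G_\varepsilon(x)=\int_{\varepsilon^2}^\infty(4\pi t)^{-d/2}e^{-t-|x|^2/4t}dt,\qquad g_\varepsilon(\xi)=\int_{\varepsilon^2}^\infty(4\pi t)^{-1/2}e^{-t(1+|\xi|^2)}dt.$$
Then $G_0$ is the kernel of $(1-\Delta)^{-1}$ on $\mathbb R^d$, and $g_\varepsilon$ is the Fourier transform of $G_\varepsilon|_{\mathbb R^n}$. In particular,
$$g_0(\xi)=\tfrac12(1+|\xi|^2)^{-1/2},\qquad I(G_0)=\tfrac12,\qquad I(G_0-G_\varepsilon)\le\varepsilon.$$

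Let $S_{\ell,\varepsilon}$ be the operator on $L^2(\sigma)$ with kernel $\ell^{-n}G_\varepsilon((x-y)/\ell)$, and let $S_\ell=S_{\ell,0}$. For an operator $S$, write $S^A=1_AS1_A$. Heat kernels are positive definite, so (1) and Schur's test give
$$\|S_\ell\|\le M/2,\qquad 0\le S_{\ell,\varepsilon}\le S_\ell\le S_{\ell,\varepsilon}+M\varepsilon.\tag{2}$$

Let $X_\ell$ be $H^1(\mathbb R^d)$ with the norm
$$\|U\|_\ell^2=\int\big(\ell|\nabla U|^2+\ell^{-1}U^2\big)dx,$$
and define $X_\ell(\Omega)$ likewise. By Plancherel's theorem,
$$\langle S_\ell f,f\rangle=(2\pi)^{-d}\int_{\mathbb R^d}\frac{\ell}{1+\ell^2|\xi|^2}\,|\widehat{f\sigma}(\xi)|^2d\xi.\tag{3}$$
This is the squared norm of $f\sigma$ in the dual of $X_\ell$. Hence restriction to $\Gamma$ extends from $C_c^\infty$ to a trace operator $\gamma:X_\ell\to L^2(\sigma)$ with $\gamma\gamma^*=S_\ell$ and $\|\gamma\|^2\le M/2$. Adjoints always refer to these $\ell$-dependent norms.

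### Cubes

Let $\ell\le1/2$ and $0<\delta\le1/d$. Let $\mathcal Q$ be the family of half-open grid cubes of side $\delta\ell$ that meet $\Gamma_\ell$. They have diameter less than $\ell$, so (A2) gives
$$\#\mathcal Q\le C\delta^{-d}\ell^{-n}.\tag{4}$$
Let $U_Q$ be the Lebesgue mean of $U$ on $Q$, and put $\gamma_\delta U=\sum_{Q\in\mathcal Q}U_Q1_Q\in L^2(\sigma)$.

Apply the trace bound at scale $\delta\ell$ to $\chi_Q(U-U_Q)$, where the cutoff $\chi_Q$ equals $1$ on $Q$ and is supported in $3Q$. Poincaré's inequality and summation over $Q$ give
$$\|\gamma U-\gamma_\delta U\|^2\le C\delta\ell\|\nabla U\|^2\le C\delta\|U\|_\ell^2.\tag{5}$$
In particular, $\gamma$ is compact.

### The Neumann-to-Dirichlet operator

Cover the $\ell$-neighbourhood of $\overline\Omega$ by balls $B$ of radius $2\ell$, centred in $\overline\Omega$, with bounded overlap. By (G1) and Poincaré's inequality,
$$\int_BU^2\le C\int_{B\cap\Omega}U^2+C\ell^2\int_B|\nabla U|^2.$$
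Take a smooth cutoff $\zeta_\ell$ supported in that neighbourhood, equal to $1$ on $\overline\Omega$, with $|\nabla\zeta_\ell|\le C/\ell$. Then
$$\|\zeta_\ell U\|_\ell^2\le C\ell^{-1}\|U\|^2_{L^2(\Omega)}+C\ell\|\nabla U\|^2_{L^2(\mathbb R^d)}.$$
This has two consequences. First, the extension operators $\mathcal E_\ell=\zeta_\ell\mathcal E:X_\ell(\Omega)\to X_\ell$ are uniformly bounded. Second, if $U=0$ in $\Omega$, then $\gamma U=\gamma(\zeta_\ell U)\to0$ as $\ell\to0$, so $\gamma U=0$.

Thus the trace $\gamma_\Omega=\gamma\mathcal E_\ell$ on $H^1(\Omega)$ does not depend on the extension. It is compact, and so is the embedding $H^1(\Omega)\subset L^2(\Omega)$. Hence $q_\alpha$ is closed and bounded below, and $L_\alpha$ has discrete spectrum.

Put $T_\ell=\gamma_\Omega\gamma_\Omega^*$. Let $\nu(s,Z)$ be the number of singular values of $Z$ greater than $s$. The min-max principle gives the Birman–Schwinger identity
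$$N(\alpha,-s^2\alpha^2)=\nu(s,T_\ell),\qquad \alpha^{-1}=s\ell.\tag{6}$$

### Passing to energy zero

Suppose that $u\in H^1(\Omega)$ satisfies the $1+\#\mathcal Q$ linear conditions $\int_\Omega u=0$ and $(\mathcal Eu)_Q=0$ for $Q\in\mathcal Q$. Poincaré's inequality on the cubes, and then on $\Omega$, gives
$$\|u\|_{L^2(\Omega\cap\Gamma_\ell)}\le C\delta\ell\|\nabla\mathcal Eu\|\le C\delta\ell\|\nabla u\|_{L^2(\Omega)}.\tag{7}$$

**Lemma 3.** *Let $\eta,\alpha>0$ and $\ell\le1/2$. There is a subspace of $H^1(\Omega)$ of dimension at least $N(\alpha,0)-C_\eta\ell^{-n}$, consisting of functions that vanish outside $\Gamma_\ell$, on which $q_{(1+\eta)\alpha}[v]+\ell^{-2}\|v\|^2$ is negative definite. Consequently,*
$$\Phi_\pm(0)=\lim_{\lambda\downarrow0}\Phi_\pm(\lambda).$$

*Proof.* Impose the conditions preceding (7) on the negative spectral subspace of $L_\alpha$. Let $v=\chi u$, where $0\le\chi\le1$ is smooth, equals $1$ near $\Gamma$, is supported in $\Gamma_\ell$, and satisfies $|\nabla\chi|\le C/\ell$. For $u\ne0$, (7) gives
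$$\|\nabla v\|^2+\ell^{-2}\|v\|^2\le(1+C\delta)\|\nabla u\|^2<(1+C\delta)\alpha\|\gamma_\Omega v\|^2.$$
In particular $u\mapsto v$ is injective. Choosing $C\delta\le\eta$ and using (4) proves the first claim.

Now take $\ell^{-2}=\lambda(1+\eta)^2\alpha^2$. This yields
$$\Phi_\pm(\lambda)\le\Phi_\pm(0)\le(1+\eta)^n\big(\Phi_\pm(\lambda)+C_\eta\lambda^{n/2}\big).$$
Let $\lambda\to0$ and then $\eta\to0$. ∎

## 3. An effective operator on a rough boundary

Call a family of compact operators $Z_\ell$ *negligible* if $\nu(s,Z_\ell)=o(\ell^{-n})$ as $\ell\to0$, for every $s>0$. Write $Y_\ell\approx Z_\ell$ if the difference is negligible. We use Ky Fan's inequality
$$\nu(s+t,Y+Z)\le\nu(s,Y)+\nu(t,Z).$$
Negligibility is preserved by sums, adjoints, multiplication by uniformly bounded families, and norm limits that are uniform in $\ell$. It follows from $Z_\ell Z_\ell^*\approx0$, and also from the Hilbert–Schmidt bound $\|Z_\ell\|_{HS}^2=o(\ell^{-n})$.

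**Proposition 4.** $\ T_\ell\approx2S_\ell^F+S_\ell^K$.

The proof needs two lemmas.

**Lemma 5.** *Let $Z_\ell=B_\ell\gamma^*1_{A_\ell}$, where the $B_\ell$ are uniformly bounded operators on $X_\ell$ and the $A_\ell\subset\Gamma$ are Borel sets. If $\sum_{Q\in\mathcal Q}\|Z_\ell1_Q\|_\ell^2\to0$ for each fixed $\delta$, then $Z_\ell\approx0$.*

*Proof.* The functionals $U\mapsto(\delta^d\ell^n)^{1/2}U_Q$ are orthonormal on $L^2(\ell^{-1}dx)$, and $X_\ell$ embeds contractively in that space. Hence
$$\|Z_\ell\gamma_\delta\|_{HS}^2\le\delta^{-d}\ell^{-n}\sum_Q\|Z_\ell1_Q\|_\ell^2=o(\ell^{-n}).$$
By (5), $Z_\ell\gamma\approx0$. Therefore $Z_\ell Z_\ell^*=Z_\ell\gamma B_\ell^*\approx0$. ∎

Let $\mathcal R:X_\ell\to X_\ell(\Omega)$ be restriction, and let $\Pi=\mathcal R^*\mathcal R$. Put $\vartheta=\frac12$ on $F$ and $\vartheta=1$ on $K$. Define
$$\rho_\ell(y)=\ell^{-n}\sup\big\{\|(\Pi-\vartheta(y))\gamma^*f\|_\ell^2:\ |f|\le1_{B(y,\ell)}\big\}.$$
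The supremum can be restricted to $f$ with compact support in the ball. So $\rho_\ell$ is lower semicontinuous on $F$ and on $K$, and is therefore Borel.

**Lemma 6.** *For $\sigma$-a.e. $y$, $\ \rho_\ell(y)\to0$ as $\ell\to0$.*

*Proof.* By (G1)–(G3), we may assume that $\Omega_\ell=(\Omega-y)/\ell$ converges locally in measure to a set $H$, and that one of the following holds:

* $y\in K$ and $H=\mathbb R^d$;
* $y\in F$, $H$ is a half-space, and $\sigma^\Gamma_{y,\ell}\to\mathcal H^n|_{\partial H}$.

Take any sequence $\ell\to0$ and any $|f_\ell|\le1_{B(y,\ell)}$. Put $\mu_\ell=f_\ell(y+\ell\,\cdot)\,\sigma^\Gamma_{y,\ell}$ and $W_\ell=(1-\Delta)^{-1}\mu_\ell$. By scaling, $\ell^{-n/2}\|(\Pi-\vartheta(y))\gamma^*f_\ell\|_\ell$ is the norm of the functional
$$\Psi\mapsto\int(1_{\Omega_\ell}-\vartheta(y))\,(\nabla W_\ell\cdot\nabla\Psi+W_\ell\Psi)\,dx\tag{8}$$
on $H^1(\mathbb R^d)$. It suffices to show that this norm tends to $0$ along a subsequence.

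The measures $\mu_\ell$ have bounded total variation and are supported in the closed unit ball. Along a subsequence they converge to a measure $\mu$, so $\hat\mu_\ell\to\hat\mu$ pointwise and boundedly. The first bound in (1) gives
$$\int\frac{1-e^{-\varepsilon^2(1+|\xi|^2)}}{1+|\xi|^2}|\hat\mu_\ell|^2d\xi=(2\pi)^d\iint(G_0-G_\varepsilon)(x-x')\,d\mu_\ell(x)\,d\mu_\ell(x')\le C\varepsilon.$$
This controls the frequencies $|\xi|\ge1/\varepsilon$ uniformly in $\ell$. Hence $\mu_\ell\to\mu$ in $H^{-1}$, and $W_\ell\to W=(1-\Delta)^{-1}\mu$ in $H^1$. The functionals (8) therefore converge in norm to the same expression with $H,W$ in place of $\Omega_\ell,W_\ell$.

If $y\in K$, this limit is zero because $1_H-\vartheta(y)=0$.

If $y\in F$, then $\mu$ is supported on $\partial H$, so $W$ is even across $\partial H$. For $\Psi\in C_c^\infty$, let $\Psi^e$ be the even extension of $\Psi|_H$. Then
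$$\langle W,\Psi\rangle_{H^1(H)}=\tfrac12\langle W,\Psi^e\rangle_{H^1(\mathbb R^d)}=\tfrac12\int\Psi\,d\mu=\tfrac12\langle W,\Psi\rangle_{H^1(\mathbb R^d)}.$$
So the limit is again zero. ∎

*Proof of Proposition 4.* Let $A$ be $F$ or $K$, let $\vartheta_A$ be the value of $\vartheta$ on $A$, and set $Z_\ell=(\Pi-\vartheta_A)\gamma^*1_A$. Fix $\tau>0$.

If $Q\cap A$ contains a point $y$ with $\rho_\ell(y)\le\tau$, then $\|Z_\ell1_Q\|_\ell^2\le\tau\ell^n$, because $Q\subset B(y,\ell)$. For the other cubes, use $\|Z_\ell1_Q\|_\ell^2\le C\sigma(Q\cap A)$. By (4),
$$\sum_Q\|Z_\ell1_Q\|_\ell^2\le C\delta^{-d}\tau+C\sigma(\{\rho_\ell>\tau\}).$$
Since $\tau$ is arbitrary, Lemmas 6 and 5 give $Z_\ell\approx0$. Adding the two cases, we get $\Pi\gamma^*\approx\gamma^*\vartheta$.

Multiply on the left by the uniformly bounded family $\gamma_\Omega\mathcal E_\ell^*$. We have $\mathcal E_\ell^*\Pi=\mathcal R$, $\ \gamma_\Omega\mathcal R=\gamma$ and $\mathcal E_\ell^*\gamma^*=\gamma_\Omega^*$. Hence
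$$S_\ell\approx T_\ell\vartheta,\qquad\text{and, taking adjoints,}\qquad S_\ell\approx\vartheta T_\ell.$$
The diagonal blocks give $T_\ell^F\approx2S_\ell^F$ and $T_\ell^K\approx S_\ell^K$. The off-diagonal block gives $1_FT_\ell1_K\approx\frac121_FT_\ell1_K$, so this block and its adjoint are negligible. ∎

## 4. The spectrum of the single layer operator

### Rectifiable sets

**Lemma 7.** *If the Borel set $A\subset\Gamma$ is rectifiable and $s>0$, then*
$$\lim_{\ell\to0}(s\ell)^n\nu(s,S_\ell^A)=c_n\,\sigma(A)\,(\tfrac14-s^2)_+^{n/2}.$$

*Proof.* We use the moment method familiar from Szegő's limit theorem. Fix $\varepsilon>0$ and an integer $m\ge2$. With $z_0=z_m=0$,
$$\ell^n\operatorname{tr}(S^A_{\ell,\varepsilon})^m=\int_A\bigg[\int\prod_{j=1}^mG_\varepsilon(z_j-z_{j-1})\prod_{j=1}^{m-1}d\sigma^A_{y,\ell}(z_j)\bigg]d\sigma(y).$$
The function $G_\varepsilon$ is continuous and bounded by $C_\varepsilon e^{-|x|/2}$. By (A2), the inner integral is bounded and has small tails, uniformly in $y$ and $\ell$. By (G2), for a.e. $y\in A$ it converges to the corresponding integral over a hyperplane. Dominated convergence gives
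$$\ell^n\operatorname{tr}(S^A_{\ell,\varepsilon})^m\to\sigma(A)(2\pi)^{-n}\int_{\mathbb R^n}g_\varepsilon^m\,d\xi.$$

Let $s_j\in[0,M/2]$ be the eigenvalues of $S^A_{\ell,\varepsilon}$. By Weierstrass's theorem, the measures $\ell^n\sum_js_j^2\delta_{s_j}$ converge weakly to the image of $\sigma(A)(2\pi)^{-n}g_\varepsilon^2\,d\xi$ under $g_\varepsilon$. The level sets of $g_\varepsilon$ are null, so
$$\ell^n\nu(s,S^A_{\ell,\varepsilon})\to\sigma(A)(2\pi)^{-n}|\{g_\varepsilon>s\}|\qquad(s>0).$$
Let $\varepsilon\to0$, using (2) and $0\le g_0-g_\varepsilon\le\varepsilon$. Since $|\{g_0>s\}|=\omega_ns^{-n}(\frac14-s^2)_+^{n/2}$, the claim follows. ∎

### The set $K$

Let $k_-(s)$ and $k_+(s)$ be the lower and upper limits of $(s\ell)^n\nu(s,S_\ell^K)$ as $\ell\to0$. They are finite by (4) and (5).

With $t=s\ell$, this quantity equals $t^n\nu(t,\ell S_\ell^K)$. By (3), $\ell S_\ell$ increases with $\ell$. Hence the functions $k_\pm$ are nonincreasing, and
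$$k_-(s)\le k_0:=\liminf_{t\to0}t^n\nu(t,S_1^K).\tag{9}$$

The next result does not assume that $K$ is rectifiable.

**Proposition 8.**

* (a) *For $s>1/2$, $\ k_+(s)=0$.*
* (b) *For $0<s\le1/2$, $\ k_-(s)\le0.98\,w(s^2)D$.*
* (c) *If $D>0$, then $k_-(s)>0$ for some $s>0$.*

*Proof of (a).* Choose $s'\in(\frac12,s)$ and let $A_\ell=\{y\in\Gamma:(S_\ell1)(y)>s'\}$. Since $I(G_0)=\frac12$, the second bound in (1) gives $\sigma(A_\ell)\to0$. By Lemma 5, $\gamma^*1_{A_\ell}\approx0$, so $S_\ell\approx S_\ell^{\Gamma\setminus A_\ell}$. The last operator has norm at most $s'$ by Schur's test. Thus $\nu(s,S_\ell^K)\le\nu(s,S_\ell)=o(\ell^{-n})$.

*Proof of (b) for $n=1,2$.* We claim that, as $\varepsilon\to0$,
$$\operatorname{tr}(S^K_{1,\varepsilon})^n\le\big(n2^{-n}c_nD+o(1)\big)\log(1/\varepsilon).\tag{10}$$
For $n=1$, the trace is $DG_\varepsilon(0)$, and $G_\varepsilon(0)\sim\frac1{2\pi}\log(1/\varepsilon)$. This gives (10), since $c_1=1/\pi$.

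For $n=2$, we have $G_\varepsilon(x)\le(4\pi\max(|x|,\varepsilon))^{-1}$, so
$$\int G_\varepsilon(x-y)^2d\sigma(x)\le\frac1{8\pi^2}\int_\varepsilon^\infty\sigma(B(y,r))\frac{dr}{r^3}.$$
After division by $\log(1/\varepsilon)$, the right side is uniformly bounded for small $\varepsilon$. By (G2), its upper limit is at most $1/(8\pi)=c_2/2$ for a.e. $y$. Integrating over $K$ and using Fatou's lemma proves (10).

On the other hand, (2) gives, for every $k'<k_0$,
$$\operatorname{tr}(S^K_{1,\varepsilon})^n\ge\int_0^\infty nt^{n-1}\nu(t+M\varepsilon,S_1^K)\,dt\ge(nk'-o(1))\log(1/\varepsilon).$$
Hence $k_0\le2^{-n}c_nD$. For $s\le\frac12$, this is at most $3^{-n/2}w(s^2)D$. Now use (9).

*Proof of (b) for $n\ge3$.* Set
$$\lambda=s^2,\qquad t=s\ell,\qquad b=\frac n{n-1},\qquad\beta=\sqrt{1-4\lambda/b^2},\qquad R=\frac{b(1+\beta)}2.$$
Then $\beta=(R^2-\lambda)/(R^2+\lambda)$. Therefore, for $r>0$,
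$$\frac1{r^2+\lambda}-\frac{2R/b}{r^2+R^2}=\frac{\beta(R^2-r^2)}{(r^2+\lambda)(r^2+R^2)}\le\psi(r):=\frac{\beta(R^2-r^2)_+}{r^2(r^2+R^2)}.$$
In the representation (3), $s^{-1}S_\ell$ has multiplier $t/(t^2|\xi|^2+\lambda)$. It follows that
$$s^{-1}S_\ell^K\le\tfrac2b\,S^K_{t/R}+Y_t,\tag{11}$$
where $Y_t\ge0$ is the operator on $L^2(K,\sigma)$ with multiplier $t\psi(t|\xi|)$. The unit sphere of $\mathbb R^d$ has area $2\pi\omega_{n-1}$, so
$$t^n\operatorname{tr}Y_t=D(2\pi)^{-n}\omega_{n-1}\beta R^{n-1}J_n,\qquad J_n=\int_0^1\frac{1-r^2}{1+r^2}\,r^{n-2}dr.$$

Let $0<\tau<1/n$. By (a), the first term on the right of (11) has $o(t^{-n})$ eigenvalues above $1/b+\tau$. Since $1-1/b=1/n$, Ky Fan's inequality gives
$$\nu(s,S^K_\ell)\le o(t^{-n})+\frac{\operatorname{tr}Y_t}{1/n-\tau}.$$
Letting $t\to0$ and then $\tau\to0$, we obtain
$$k_+(s)\le c_nD\,\theta_n\,\beta\,(R/b)^{n-1},\qquad\theta_n=\frac{\omega_{n-1}}{\omega_n}\,n\,b^{n-1}J_n.$$

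It remains to estimate the factors. We have $\beta\le1-2\lambda/b^2$ and $R/b\le1-\lambda/b^2$. Also $(n+1)/b^2=n(1-\frac1n)(1-\frac1{n^2})\ge\frac{16}{27}n$. Therefore
$$\beta(R/b)^{n-1}\le e^{-(n+1)\lambda/b^2}\le e^{-16n\lambda/27}\le(1-\lambda)^{n/2}.$$
The last step uses $-\log(1-\lambda)\le4\lambda\log\frac43\le\frac{32}{27}\lambda$ on $[0,\frac14]$.

For $n=3$, direct integration gives
$$\theta_3=\tfrac{81}{16}\big(\log2-\tfrac12\big)=0.9778\ldots<0.98.$$
For $n\ge4$, note that $\frac{1-r^2}{1+r^2}=\tanh\log\frac1r\le\log\frac1r$, so $J_n\le(n-1)^{-2}$. Log-convexity of the Gamma function gives $\omega_{n-1}/\omega_n\le\sqrt{(n+1)/(2\pi)}$. Hence
$$\theta_n\le\frac{\sqrt{n+1}}{\sqrt{2\pi}\,(n-1)}\Big(\frac n{n-1}\Big)^n.$$
Both factors decrease with $n$, and their product at $n=4$ is $0.9397\ldots$. This proves (b).

*Proof of (c).* Let $Y=S^K_{\ell,1}$, so $0\le Y\le S_\ell^K$. Then $\operatorname{tr}Y=G_1(0)D\ell^{-n}$. Taking $\delta=1/d$ and using Cauchy–Schwarz and (4),
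$$\operatorname{tr}Y^2\ge c\,\ell^{-2n}\sum_Q\sigma(K\cap Q)^2\ge c\,D^2\ell^{-n}.$$
Since $\operatorname{tr}Y^2\le s\operatorname{tr}Y+M^2\nu(s,Y)$, the claim follows for small $s$. ∎

## 5. Proofs of the theorems

### Proof of Theorem 2

Lemma 7 with $A=F$ gives $(s\ell)^n\nu(s,2S_\ell^F)\to w(s^2)P$. The two operators in Proposition 4 act on orthogonal subspaces, so their counting functions add. By (6) and Ky Fan's inequality, for $s>0$,
$$w(s^2)P+k_\pm(s+0)\le\Phi_\pm(s^2)\le w(s^2)P+k_\pm(s-0).\tag{12}$$

For $\lambda>0$, part (a) now follows from Proposition 8(a), part (b) from Lemma 7 with $A=K$, and part (c) from Proposition 8(a),(b). Lemma 3 extends (b) and (c) to $\lambda=0$.

Finally, (12) and Lemma 3 give $\Phi_-(0)\ge c_nP+\lim_{s\downarrow0}k_-(s)$. Since $k_-$ is nonincreasing, Proposition 8(c) proves (d). ∎

### Proof of Theorem 1

The implications $3\Rightarrow1\Rightarrow2$ are immediate. Theorem 2(c) gives $2\Rightarrow4$, because $w(\lambda)>0$ for $\lambda<1$.

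**$4\Rightarrow3$.** If $D=0$, then $\Gamma$ is rectifiable. By Theorem 2(b), $\alpha^{-n}N(\alpha,-\lambda\alpha^2)\to w(\lambda)\mathcal H^n(\Gamma)$ for each $\lambda\ge0$. These functions are nonincreasing in $\lambda$, and the limit is continuous and vanishes for $\lambda\ge1$. The convergence is therefore uniform, which settles $E\le0$.

Now let $E>0$, and fix small $\eta,\ell>0$. Write $N^{\rm Dir}(O,E)$ for the Dirichlet counting function of a bounded open set $O$. The classical Weyl law holds for every such set [FLW], so
$$\big|N^{\rm Dir}(O,E)-c_d|O|E^{d/2}\big|\le\eta E^{d/2}+C_{\eta,O}.$$

For the lower bound, combine the subspace of Lemma 3 with Dirichlet eigenfunctions of $O_\ell=\{x\in\Omega:\operatorname{dist}(x,\Gamma)>\ell\}$. The two families live on disjoint sets, so
$$N(\alpha,E)\ge N\big(\tfrac\alpha{1+\eta},0\big)+N^{\rm Dir}(O_\ell,E)-C_\eta\ell^{-n}.\tag{13}$$

For the upper bound, choose smooth functions with $\chi_1^2+\chi_2^2=1$, where $\chi_1$ equals $1$ near $\Gamma$ and is supported in $\Gamma_\ell$. Put $u_j=\chi_ju$. With $E'=E+C_\ell$, the IMS localization formula gives
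$$q_\alpha[u]-E\|u\|^2\ge\sum_{j=1}^2\big(q_\alpha[u_j]-E'\|u_j\|^2\big).$$
The right side is nonnegative once we impose three sets of linear conditions:

* $N^{\rm Dir}(\Omega,E')$ conditions make the term with $u_2\in H^1_0(\Omega)$ nonnegative.
* $N(\frac\alpha{1-\eta},0)$ conditions give $q_\alpha[u_1]\ge\eta\|\nabla u_1\|^2$.
* The conditions preceding (7), applied to $u_1$ with $\delta=\min\big(\frac1d,\,c\ell^{-1}\sqrt{\eta/E'}\big)$, give $\eta\|\nabla u_1\|^2\ge E'\|u_1\|^2$.

Using (4), we get
$$N(\alpha,E)\le N\big(\tfrac\alpha{1-\eta},0\big)+N^{\rm Dir}(\Omega,E')+C\ell\,(E'/\eta)^{d/2}+C\ell^{-n}.\tag{14}$$

Divide (13) and (14) by $\alpha^n+E^{d/2}$. Let $\alpha\to\infty$, then $\ell\to0$, and then $\eta\to0$. This gives, uniformly in $E>0$,
$$N(\alpha,E)=c_d|\Omega|E^{d/2}+c_n\mathcal H^n(\Gamma)\alpha^n+o(\alpha^n+E^{d/2}).$$
Finally, $(\alpha^2+E)^{n/2}-\alpha^n=o(\alpha^n+E^{d/2})$ uniformly, as one sees by treating $E\le\eta\alpha^2$ and $E>\eta\alpha^2$ separately. This proves condition 3.

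**$4\Leftrightarrow5$.** The implication $4\Rightarrow5$ is part of (G3). The converse is contained in [ABHM] for $d\ge3$. Here is a short proof valid for all $d$.

Suppose that $\Gamma$ is rectifiable and $D>0$. Choose $y\in K$ where $\Omega$ has density $1$ and $\sigma^\Gamma_{y,\ell}\to\mathcal H^n|_\Lambda$, for a hyperplane $\Lambda$ with unit normal $e$. By the lower Ahlfors bound, $(\Gamma-y)/\ell\to\Lambda$ locally in the Hausdorff sense.

For small $\ell$, the balls $B(y\pm\ell e,\ell/2)$ therefore miss $\Gamma$. Both lie in $\Omega$, because the density is $1$. Join their centres by a curve as in the definition of a uniform domain. It crosses $y+\Lambda$ at a point $z$ with $|z-y|\le(2C_0+1)\ell$ and $\operatorname{dist}(z,\Gamma)\ge\ell/C_0$. This contradicts the Hausdorff convergence. ∎

## 6. Examples

Let $\Omega=B\setminus K$, where $B$ is a large ball centred at $0$. Suppose that the compact set $K\subset B$ satisfies the bounds in (A2) and is *removable*, meaning $H^1(B\setminus K)=H^1(B)$. Then $\Omega$ is admissible, $F=\partial B$ and $D=\mathcal H^n(K)$. By absolute continuity on lines, $K$ is removable if its projections on the coordinate hyperplanes are null sets.

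**Example 1: failure in every dimension.** Let $K=\mathcal C^d$, where $\mathcal C\subset[0,1]$ is the symmetric Cantor set with ratio $2^{-d/n}<\frac12$. For $d=2$ this is the four-corner Cantor set. The set $K$ is self-similar of dimension $n$ with disjoint pieces, so it is Ahlfors regular. Its coordinate projections are null. Theorem 2 gives
$$c_nP<\liminf_{\alpha\to\infty}\alpha^{-n}N(\alpha,0)<c_n\mathcal H^n(\Gamma).$$
So Weyl's law at energy zero fails with either notion of boundary area.

**Example 2: the threshold $1/4$ is sharp.** Let $d=2$. Removable subsets of a line with positive length go back to Ahlfors and Beurling [AB]. For a direct construction, take positive integers $m_k$ and set
$$K=\{x\in[0,1]:\operatorname{dist}(m_kx,\mathbb Z)\ge4^{-k}\text{ for all }k\ge1\}\times\{0\}.$$
Then $D\ge1/3$. The jump of $u\in H^1(\Omega)$ across the axis is the trace from above of $u(x_1,x_2)-u(x_1,-x_2)$, and it vanishes off $K$.

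Apply the trace and Poincaré inequalities on the squares of side $1/m_k$ standing on $[0,1]$. They bound the squared $L^2$ norm of the jump by $C_km_k^{-1}\|\nabla u\|^2$, where $C_k$ depends only on $k$. If $m_k\ge kC_k$ for all $k$, the jump vanishes and $K$ is removable. Theorem 2(b) then gives $\Phi_\pm(\lambda)>w(\lambda)P$ for every $\lambda<1/4$.

**Example 3: the limit need not exist.** Let $d=2$ and $m\ge3$. Divide the unit square into $m^2$ cells of side $1/m$. Keep the concentric square of side $m^{-2}$ in each cell, and iterate. Generation $k$ has $m^{2k}$ squares of side $m^{-2k}$, centred in non-overlapping cells of side $m^{1-2k}$. The limit set $K$ is Ahlfors regular and has null coordinate projections.

For $m^{-2k}\le r\le m^{2-2k}$, the natural probability measure on $K$ gives a disc of radius $r$ mass at most
$$C(1+r^2m^{4k-2})\,m^{-2k}\le2Cr,$$
with $C$ absolute. Hence $c\le D\le\sqrt2$, with $c>0$ independent of $m$.

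In each cell of generation $k$, take the logarithmic cutoff that equals $1$ on the concentric disc of radius $m^{-2k}$ and vanishes outside radius $m^{1-2k}/2$. Its Dirichlet energy is $2\pi/\log(m/2)$, and the integral of its square over $\Gamma$ is at least $Dm^{-2k}$. Thus $N(\alpha,0)\ge m^{2k}$ whenever $\alpha>2\pi m^{2k}/(D\log(m/2))$. Together with Theorem 2(c), this gives
$$\Phi_+(0)\ge\frac{c}{2\pi}\log\frac m2,\qquad\Phi_-(0)\le\frac{P+\sqrt2}{\pi}.$$
For large $m$, the ratio $N(\alpha,0)/\alpha$ therefore has no limit.
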